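\documentclass[a4paper,10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newcommand\R{\mathbb{R}}
\newcommand\cK{\mathcal{K}}
\newcommand\cE{\mathcal{E}}
\newcommand\one{\mathbf{1}}
\newcommand\dd{\mathrm{d}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{hyp}{Hypothesis}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{Scattering resonances of large truncated potentials\\ in dimension two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the asymptotic distribution of the scattering resonances of $-\Delta+q\one_{|x|\le R}$ in $\R^d$, $d\geq 2$, as $R\to\infty$. For any bounded potential to which a generic constant has been added, and almost surely for the Anderson model, the resonances split into two families. The first one converges to the real axis, where it follows the density of states of $-\Delta+q$. The second one, also of size $R^d$, fills the lower quadrant according to an explicit law which does not depend on $q$. The remainder is $O(R^{d-1})$ up to logarithms. On average over the added constant, the first family lies within any distance $\delta\gg R^{-1}\log R$ of the real axis.
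\end{abstract}

\section{Introduction}

\subsection{Counting scattering resonances}

Let $P$ be a Schr\"odinger operator on $\R^d$ with a real, bounded, compactly supported potential. The cut-off resolvent $\chi(P-z^2)^{-1}\chi$ continues meromorphically across the positive real axis, and its poles are the \emph{scattering resonances}. The real part of a resonance is a frequency, and the modulus of its imaginary part, or \emph{width}, is a decay rate. We refer to \cite{DZ} for the general theory.

In dimension one, resonances obey a Weyl law \cite{Z87}. In odd dimension $d\ge3$, a disc of radius $r$ contains $O(r^d)$ of them \cite{Z89a}. Asymptotics have been obtained for radial potentials with a jump \cite{Z89b,St}, and for generic members of holomorphic families containing such a potential \cite{C12,DV}. The main obstacle to asymptotics is the lack of lower bounds on the determinants whose zeros are the resonances.

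\subsection{Resonances of large samples}

The results above concern one potential at high frequency. To model a large piece of material, one rather takes a potential $q$ on all of $\R^d$, say periodic or random, and studies
$$P_R:=-\Delta+q\one_{B_R},\qquad B_R:=\{|x|<R\},$$
at bounded frequency as $R\to\infty$. Waves can only leave the sample through its surface, which is small compared with its volume. This suggests the following question.
\begin{equation}\label{Q}
\text{Do the resonances of $P_R$ converge to the real axis, and recover the spectrum of $-\Delta+q$?}
\end{equation}

In dimension one, periodic samples were studied in \cite{BG,Ia}. Klopp \cite{K} described the resonances of periodic and random samples on $\mathbb Z$ in great detail. Question (\ref{Q}) is raised by Ingremeau in \cite{I1}, as the motivation for that paper. He answers its analogue positively for unbalanced quantum graphs with few leads (see also \cite{I2}), and asks how many resonances lie at a depth which is a negative power of the size of the system. We are not aware of an earlier answer to (\ref{Q}) for extended potentials in dimension $d\ge2$.

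\subsection{Our results}

\paragraph{Presentation of the main result}
We answer (\ref{Q}) in every dimension $d\ge2$. The spectrum is recovered, but a positive proportion of the resonances does not converge to the real axis.

\begin{quote}\itshape
Let $V$ be a bounded real potential which has a density of states, and let $q=V+t$. For all $t\in\R$ outside a set of Hausdorff dimension zero, as $R\to\infty$ through the integers,
$$\frac1{R^d}\sum_{z\text{ resonance of }P_R}\delta_z\ \longrightarrow\ |B_1|\,n_q+\sigma\qquad\text{vaguely on }\{\Re z>0\}.$$
Here $n_q$ is the density of states of $-\Delta+q$ in the variable $z=\sqrt E$, and $\sigma$ is the measure (\ref{sigma}), which depends only on $d$. For the Anderson model, this holds almost surely, with no constant added.
\end{quote}

The measure $\sigma$ gives no mass to the real axis, and its support is the whole lower quadrant. It is the limiting distribution of the resonances of an impenetrable ball of radius $R$. So the surface does decouple the sample from the space around it, but this space has about $R^d$ resonances of its own. This has no counterpart in dimension one or on graphs with leads.

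\paragraph{Resonances close to the real axis}
The estimates are quantitative and uniform in the potential. On average over $t$, resonances at depth $\delta$ are counted with an error $O(R^{d-1}\delta^{-1}\log R)$. Hence the whole density of states is already present in any strip of depth $\delta\gg R^{-1}\log R$. For comparison, $1/R$ is the order of the widths found in \cite{K} for periodic samples. For $(\log R/R)^{2/5}\ll\delta\ll1$, the number of resonances at depth of order $\delta$ is of order $R^d\delta^{3/2}$, and we obtain an asymptotic equivalent for it.

Some exceptional values of $t$ must be allowed, since there are no resonances when $q=0$. We cannot decide whether a given non-constant periodic potential is exceptional; for all potentials we only have the upper bound of Remark \ref{rem:upper}. We also treat only balls, and we do not describe the law of the widths at scale $1/R$.

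\paragraph{Relation to other works}
As in \cite{I1}, we compare $P_R$ with a decoupled system through a relative determinant, which we must bound from below. A decoupling into an interior and an exterior problem underlies the work of Cardoso, Popov and Vodev \cite{CPV} on transparent obstacles. It is also used by Sj\"ostrand \cite{Sj}, who proved a Weyl law in a strip of width $h^{2/3}$ for smooth semiclassical potentials in a strictly convex domain, after a random perturbation with many parameters. With $h=1/R$, our potentials are merely bounded and vary on the scale $h$. We use a single parameter, and we reach the whole quadrant.

The idea of exploiting subharmonicity in a parameter of the potential is due to Christiansen \cite{C05,C12}, and Dinh and Vu \cite{DV} made it quantitative. These works start from a member of the family whose resonances are known. Our family contains no such member. We use instead large positive values of $t$, for which the sample acts as an obstacle, and we return to bounded values through a sector of opening $3\pi/2$. It matters that the opening exceeds $\pi$: this makes the loss integrable near the resonances of the obstacle.

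\paragraph{Organisation of the paper}
Section \ref{s:results} contains the precise statements. Section \ref{s:det} reduces them to an estimate on a determinant defined on the sphere $\partial B_R$. Section \ref{s:tools} gives two lemmas on superharmonic functions, which are used in Section \ref{s:key} to prove this estimate. The theorems follow in Section \ref{s:end}.

\section{The framework and the statements}\label{s:results}

Throughout, $d\ge2$. For $q\in L^\infty(\R^d;\R)$, we denote by $\Res(q,R)$ the resonances of $P_R$ in $\{\Re z>0\}$, repeated with multiplicity. They all have negative imaginary part.

In the quadrant $\Re w\ge0$, $\Im w\le 0$, set
$$\rho(w):=\log\frac{1+\sqrt{1-w^2}}{w}-\sqrt{1-w^2}.$$
For $0\le\tau\le\pi/2$, let $w(\tau)$ be the solution of $\rho(w)=i\tau$. This is the classical curve of Olver \cite{O}. It is rectifiable, it joins $1$ to $-0.66\ldots i$, and it satisfies $|w(\tau)|\asymp1$ and $-\Im w(\tau)\asymp\tau^{2/3}$. We define
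\begin{equation}\label{sigma}
\sigma(\varphi):=\frac{2}{\pi\,(d-2)!}\int_0^\infty\!\!\int_0^{\pi/2}\varphi\big(r\,w(\tau)\big)\,r^{d-1}\,\dd\tau\,\dd r .
\end{equation}
For fixed $0<a<b$, the box $[a,b]+i[-\delta,0]$ has $\sigma$-measure of order $\delta^{3/2}$ as $\delta\to0$.

Let $\varphi\in C_c^\infty(\{\Re z>0\})$. We write $\varphi_\delta(x+iy):=\varphi(x+iy/\delta)$, and
$$T_R(q,\varphi):=\tr\big(\one_{B_R}\,g(-\Delta+q)\,\one_{B_R}\big),$$
where $g(E)=\varphi(\sqrt E)$ for $E>0$ and $g(E)=0$ otherwise. Our aim is to bound
$$\cE_R(q,\varphi,\delta):=\sum_{z\in\Res(q,R)}\varphi_\delta(z)-T_R(q,\varphi)-R^d\sigma(\varphi_\delta).$$

\begin{hyp}[\textbf{Bounds}]\label{H1}
The functions $V,W$ on $\R^d$ are real and measurable, with $|V|\le A$ and $1\le W\le A$.
\end{hyp}

The main example is $W=1$.

\begin{theorem}\label{T1}
For every $A$ and $\varphi$, there are $C,R_0$ such that the following holds. If $V,W$ satisfy Hypothesis \ref{H1}, $R\ge R_0$ and $1/R\le\delta\le1$, then
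$$\int_{-A}^A|\c\E_R(V+tW,\varphi,\delta)|\,\dd t\le C\,\frac{R^{d-1}\log R}{\delta}.$$
\end{theorem}

If $\varphi\ge0$ is non-zero and supported in the open lower half-plane, the main term is $R^d\sigma(\varphi_\delta)\asymp R^d\delta^{3/2}$. It dominates the error when $\delta\gg(\log R/R)^{2/5}$.

Since the constants do not depend on $V$ and $W$, these functions may vary with $R$. After rescaling, Theorem \ref{T1} is therefore also a Weyl law in the whole quadrant for $-h^2\Delta+(V+tW)\one_{B_1}$.

\begin{hyp}[\textbf{Anderson}]\label{H2}
The potential is $q=V_0+\sum_{j\in\mathbb Z^d}\omega_ju(\cdot-j)$, where $V_0$ is real, bounded and $\mathbb Z^d$-periodic. The function $u\ge0$ is bounded and compactly supported, and $\sum_ju(\cdot-j)$ is bounded below by a positive constant. The $\omega_j$ are independent, with a common density which has compact support and bounded variation.
\end{hyp}

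\begin{definition}
A potential $q$ is \emph{regular} if for every $\varphi$ there is $C$ such that, for all integers $R\ge2$ and all $1/R\le\delta\le1$,
$$|\cE_R(q,\varphi,\delta)|\le C\,\frac{R^{d-1}(\log R)^3}{\delta^2}.$$
\end{definition}

\begin{theorem}\label{T2}
\begin{enumerate}
\item Under Hypothesis \ref{H1}, the potential $V+tW$ is regular for all $t\in\R$ outside a set of Hausdorff dimension zero.
\item Under Hypothesis \ref{H2}, the potential $q$ is almost surely regular.
\end{enumerate}
\end{theorem}

No localisation is assumed in the second point. It applies at all positive energies and for any strength of the disorder.

We say that $q$ has a density of states $\mathcal N_q$ if, for all $g\in C_c^\infty(\R)$,
$$R^{-d}\tr(\one_{B_R}g(-\Delta+q)\one_{B_R})\longrightarrow|B_1|\int g\,\dd\mathcal N_q.$$
This is the case for periodic and almost periodic potentials, and almost surely for ergodic ones \cite{PF}. We denote by $n_q$ the image of $\mathcal N_q|_{(0,\infty)}$ under $E\mapsto\sqrt E$.

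\begin{corollary}\label{C1}
Let $q$ be bounded and have a density of states. Let $0<a<b$, let $\delta_R\to0$, and let $N_R(q)$ be the number of resonances in $[a,b]+i[-\delta_R,0]$. The limits below are taken along integers $R$.
\begin{enumerate}
\item If $q$ is regular, then $R^{-d}\sum_{z\in\Res(q,R)}\delta_z$ converges vaguely to $|B_1|n_q+\sigma$.
\item If $q$ is regular, $n_q(\{a,b\})=0$ and $\delta_R\gg R^{-1/2}(\log R)^{3/2}$, then $R^{-d}N_R(q)\to|B_1|n_q([a,b])$.
\item If $\delta_R\gg R^{-1}\log R$, then $R^{-d}N_R(q+t)\to|B_1|n_{q+t}([a,b])$ in $L^1_{loc}(\dd t)$.
\end{enumerate}
\end{corollary}

\begin{proof}[Proof that Theorems \ref{T1} and \ref{T2} imply Corollary \ref{C1}]
The first point is the case $\delta=1$ of the definition.

For the other two, bound the indicator function of $[a,b]+i[-1,1]$ from above and from below by smooth functions $\varphi(x+iy)=\psi(x)\chi(y)$ with $\chi(0)=1$. Then $\sigma(\varphi_{\delta_R})\to0$. The error is $o(R^d)$, by regularity in the second point and by Theorem \ref{T1} in the third. In the third point, $R^{-d}T_R(q+t,\varphi)$ converges boundedly, and $a$ or $b$ is an atom of $n_{q+t}$ for at most countably many $t$. It remains to let $\psi$ tend to $\one_{[a,b]}$.
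\end{proof}

The same estimates apply to a fixed potential at high frequency. Unlike in \cite{C12,DV}, the family of potentials need not contain a radial one.

\begin{corollary}\label{C2}
Assume Hypothesis \ref{H1}. For all $t$ outside a set of Hausdorff dimension zero, the measures $R^{-d}\sum_{z\in\Res(V+tW,1)}\delta_{z/R}$ converge vaguely to $|B_1|n_0+\sigma$, where $n_0=d\,|B_1|(2\pi)^{-d}k^{d-1}\dd k$.
\end{corollary}

\section{Resonances and a determinant on the sphere}\label{s:det}

From now on, we fix $0<a<b$ such that $\varphi$ is supported in $[a,b]+i[-b,b]$. We work in the reflected box
$$\cK:=\{z=x+iy:\ a\le x\le b,\ 0<y\le b\}.$$
The radius $R$ is large, and $\dd^2z$ is Lebesgue measure. Implicit constants may depend on $d,a,b,A,\varphi$ and on a bound for $\|q\|_\infty$. They do not depend on $R$, $\delta$ or $z$.

\subsection{Hankel functions}

We write $H^+_\nu=H^{(1)}_\nu$ and $H^-_\nu=H_\nu^{(2)}$, where $\nu=\ell+d/2-1$. The spherical harmonics of degree $\ell\geq 1$ form a space of dimension $m_\ell=2\nu^{d-2}/(d-2)!+O(\nu^{d-3})$.

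The function $H_\nu^+$ has no zeros in the closed upper half-plane, and finitely many in $\{\Re\xi>0\}$. The zeros of $H^-_\nu$ are their conjugates. We use two standard consequences of Olver's uniform expansions (\cite{O}, \cite[\S10.20, \S10.21(ix)]{DLMF}), valid for large $\nu$.
\begin{itemize}
\item[(O1)] There is $c_0>0$ such that $|H_\nu^\pm(\xi)|\ge e^{\nu/2}$ when $\Re\xi>0$ and $|\xi|\le c_0\nu$.
\item[(O2)] In any closed subsector of $\{\Re\xi>0\}$, the zeros of $H^+_\nu$ are simple and are given by
$$\xi_{\nu,j}=\nu\,w(\tau_j/\nu)+O(1),\qquad j\ge1.$$
Here $\tau_j=\frac23|a_j|^{3/2}=\pi j+O(1)$, and the $a_j$ are the zeros of the Airy function.
\end{itemize}

Let $Z_R$ be the set of all $z$ with $\Re z>0$ such that $H^+_\nu(Rz)=0$ for some $\ell$. These are the resonances of the Dirichlet obstacle $B_R$. Those in a fixed compact subset of $\{\Re z>0\}$ are of the form $\xi_{\nu,j}/R$, with
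\begin{equation}\label{depth}
\nu\asymp R,\qquad -\Im\xi_{\nu,j}/R\asymp(j/R)^{2/3}.
\end{equation}
We measure the distance to the conjugates of these points by
$$K(z):=1+\frac1{R\operatorname{dist}(\bar z,Z_R)}.$$

\begin{lemma}\label{L1}
For $1/R\le\delta\le1$, we have
\begin{equation}\label{cloud}
\sum_{\ell,j}m_\ell\,\varphi_\delta(\xi_{\nu,j}/R)=R^d\sigma(\varphi_\delta)+O(R^{d-1}/\delta).
\end{equation}
For all $\delta>0$, we have
\begin{equation}\label{strip}
\int_{\cK\cap\{y\le\delta\}}K(z)^{5/3}\,\dd^2z\lesssim\delta .
\end{equation}
\end{lemma}

\begin{proof}
The function $\varphi_\delta$ has Lipschitz constant $O(1/\delta)$, and $w$ has bounded variation. So (O2) gives, for each $\nu\asymp R$,
$$\sum_j\varphi_\delta(\xi_{\nu,j}/R)=\frac\nu\pi\int_0^{\pi/2}\varphi_\delta\Big(\frac\nu Rw(\tau)\Big)\dd\tau+O(1/\delta).$$
After multiplication by $m_\ell$, the sum over $\ell$ is a Riemann sum of step $1/R$ for (\ref{sigma}). This proves (\ref{cloud}).

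Next, we have
$$K(z)^{5/3}\lesssim1+\sum_{z'\in Z_R}\one_{|\bar z-z'|<1/R}\,(R|\bar z-z'|)^{-5/3}.$$
Each term of the sum has integral $O(R^{-2})$. By (\ref{depth}), no term contributes to (\ref{strip}) unless $\delta\gtrsim R^{-2/3}$, and then $O(R^2\delta^{3/2})$ terms do. Since we may assume $\delta\le b$, this proves (\ref{strip}).
\end{proof}

Let $N^\pm(z)$ and $\Theta(z)$ be the operators on $\partial B_R$ which multiply the spherical harmonics of degree $\ell$ by
$$N_\ell^\pm:=-\partial_r\log\big(r^{1-d/2}H^\pm_\nu(zr)\big)\Big|_{r=R},\qquad
\Theta_\ell:=N^-_\ell-N^+_\ell=\frac{4i}{\pi R\,H_\nu^+(Rz)H_\nu^-(Rz)}.$$
The last equality is the Wronskian identity. The operator $N^+:H^{1/2}\to H^{-1/2}$ is the outgoing Dirichlet-to-Neumann map of the exterior.

\begin{lemma}\label{L2}
Let $z\in\cK$. For all $\ell$, we have $\Re N^+_\ell\ge0$, $\Im N_\ell^+\le0$ and $|\Theta_\ell|\lesssim K(z)$. Moreover, there is a constant $C_1$ such that $|\Theta_\ell|\le e^{-\nu}$ for $\nu\ge C_1R$.
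\end{lemma}

\begin{proof}
Let $u$ be the decaying exterior solution whose boundary value is a normalised harmonic of degree $\ell$. Green's formula gives $N^+_\ell=\|\nabla u\|^2-z^2\|u\|^2$, so $\Im N_\ell^+\le0$.

The function $k(\xi):=-\xi (H_\nu^+)'(\xi)/H^+_\nu(\xi)$ is holomorphic in the upper half-plane, and $k(\xi)+i\xi$ is bounded there. On the real axis $\Re k\ge0$, because $|H^+_\nu(\xi)|$ decreases with $|\xi|$ by Nicholson's formula. The minimum principle gives $\Re k(\xi)\ge\Im\xi$. As $RN^+_\ell=d/2-1+k(Rz)$, we get $\Re N_\ell^+\ge0$.

The bound for $\nu\ge C_1R$ follows from (O1). Now let $\nu\le C_1R$ and $H=H_\nu^\pm$. The function $U=H/H'$ solves
$$U'=1+U/\xi+(1-\nu^2/\xi^2)U^2,$$
and the coefficients are bounded near $R\cK$. Suppose that $\varepsilon:=|U(\xi_0)|$ is smaller than a suitable constant. On the disc $|\xi-\xi_0|\le2\varepsilon$, we then have $|U|\le5\varepsilon$ and $|U'-1|\le1/4$. By Rouch\'e's theorem, $H$ vanishes in this disc. Therefore
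$$|H'/H|(\xi_0)\lesssim1+1/\operatorname{dist}(\xi_0,H^{-1}(0)).$$
A point of the upper half-plane is closer to the conjugate of a zero of $H^+_\nu$ than to the zero itself. Hence $|\Theta_\ell|\lesssim K(z)$.
\end{proof}

\subsection{A factorisation of the scattering determinant}

Let $\gamma$ be the trace on $\partial B_R$. On $H^1(B_R)$, we consider the form
\begin{equation}\label{form}
\mathfrak a(u,u'):=\int_{B_R}\big(\nabla u\cdot\nabla\overline{u'}+(q-z^2)u\overline{u'}\big)+\langle N^+\gamma u,\gamma u'\rangle .
\end{equation}
When it is invertible, we define $G$ on $L^2(\partial B_R)$ by $G\phi:=\gamma u$, where $\mathfrak a(u,\cdot)=\langle\phi,\gamma\,\cdot\rangle$. In other words, $(-\Delta+q-z^2)u=0$ in $B_R$, and $\partial_ru+N^+\gamma u=\phi$ on the sphere.

For real $q$, the form is invertible when $\Re z>0$ and $\Im z\ge0$. On the real axis, this follows from the Fredholm alternative and Rellich's uniqueness theorem. We set
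$$f(z):=\det\big(\mathrm{Id}+G(z)\Theta(z)\big).$$

Let $s(z)$ be the determinant of the scattering matrix of $P_R$. We use the following facts; see \cite[\S3.7, \S3.9]{DZ} for odd $d$, and \cite{C98,CH} for even $d$ and for obstacles.
\begin{itemize}
\item[(S1)] The function $s$ is meromorphic in $\{\Re z>0\}$, and has modulus one on the real axis. In the upper quadrant it is holomorphic, and its zeros are the conjugates of the resonances, with multiplicities.
\item[(S2)] (Birman--Krein formula.) For $g\in C_c^\infty((0,\infty))$,
$$\tr\big(g(P_R)-g(-\Delta)\big)=\frac1{2\pi i}\int_0^\infty g(k^2)\frac{s'(k)}{s(k)}\dd k.$$
\end{itemize}
The same facts hold for the Dirichlet Laplacian $P_{ext}$ outside $B_R$, with $g(P_{ext})$ extended by zero. Its scattering determinant is
$$s_0(z)=\prod_\ell\big(-H^-_\nu(Rz)/H^+_\nu(Rz)\big)^{m_\ell}.$$

\begin{lemma}\label{L3}
For real $q$, we have $s=s_0f$ in the upper quadrant.
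\end{lemma}

\begin{proof}
Both sides are meromorphic, and continuous up to the real axis, so we may take $z>0$. Let $h_\pm$ multiply the harmonics of degree $\ell$ by $R^{1-d/2}H_\nu^\pm(Rz)$. Outside $B_R$, a scattering solution has the form
$$u=r^{1-d/2}\big(H^-_\nu(zr)c_-+H_\nu^+(zr)c_+\big),$$
and the scattering matrix is unitarily equivalent to the map $c_-\mapsto c_+$. On the sphere,
$$\gamma u=h_-c_-+h_+c_+,\qquad\partial_ru+N^+\gamma u=-\Theta h_-c_- .$$
Thus $\gamma u=-G\Theta h_-c_-$, that is,
$$c_+=(-h_+^{-1}h_-)\big(\mathrm{Id}+h_-^{-1}G\Theta h_-\big)c_- .$$
The operator $h_-^{-1}$ is trace class and $G\Theta h_-$ is bounded. The second factor therefore has determinant $f$.
\end{proof}

\subsection{A counting formula}

\begin{proposition}\label{P1}
For every real bounded $q$ and $1/R\le\delta\le1$,
$$\cE_R(q,\varphi,\delta)=\frac1{2\pi}\int_{\cK}\log|f(z)|\,(\Delta\varphi_\delta)(\bar z)\,\dd^2z+O(R^{d-1}/\delta).$$
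In particular,
\begin{equation}\label{reduction}
|\cE_R(q,\varphi,\delta)|\lesssim\frac{R^{d-1}}\delta+\frac1{\delta^2}\int_{\cK\cap\{y\le b\delta\}}\big|\log|f|\big|\,\dd^2z .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: Green's formula.}
On the real axis, $\log|f|=0$ and $\partial_y\log|f|=if'/f$. We apply Green's formula in the upper half-plane to $\log|f|$ and $\varphi_\delta(\bar z)$. By (S1) and Lemma \ref{L3}, it gives
$$\sum_{z\in\Res(q,R)}\varphi_\delta(z)-\sum_{\ell,j}m_\ell\varphi_\delta\Big(\frac{\xi_{\nu,j}}R\Big)
=\frac1{2\pi}\int_\cK\log|f|\,(\Delta\varphi_\delta)(\bar z)\,\dd^2z+\frac1{2\pi i}\int_0^\infty\varphi\frac{f'}f\,\dd k .$$
By (S2), the last term equals $\tr(g(P_R)-g(P_{ext}))$. In view of (\ref{cloud}), it remains to show that this trace is $T_R(q,\varphi)+O(R^{d-1})$.

\textbf{Step 2: Locality of the trace.}
Let $Q$ be a unit cube at distance $L\ge1$ from the sphere. Set $P'=-\Delta+q$ if $Q\subset B_R$, and $P'=P_{ext}$ otherwise. Fix $c>\|q\|_\infty$, and write $g(E)=g_0(\sqrt{E+c})$ with $g_0\in C_c^\infty(\R)$ even. A smooth cut-off of $\widehat{g_0}$ gives $g_0=g_1+g_2$, where $g_1$ is even, $\widehat{g_1}$ is supported in $(-L,L)$, and
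$$|g_2(k)|\lesssim L^{-d-1}(1+k^2)^{-d}.$$

By finite speed of propagation, $g_1(\sqrt{P_R+c})\one_Q=g_1(\sqrt{P'+c})\one_Q$. For $P\in\{P_R,P'\}$, the heat kernel of $P+c$ is dominated by the free one, so $\tr(\one_Q(1+c+P)^{-d}\one_Q)\lesssim1$. Therefore
$$\tr\big(\one_Q(g(P_R)-g(P'))\one_Q\big)=O(L^{-d-1}).$$
For the same reason, a cube within distance $1$ of the sphere contributes $O(1)$ to each trace. Summing over a tiling of $\R^d$ by unit cubes gives the result.
\end{proof}

\section{Tools from complex analysis}\label{s:tools}

The first lemma carries a bound on a superharmonic function from a distant point to a fixed compact set.

\begin{lemma}\label{L4}
Let $S:=\{-\pi<\arg t<\pi/2\}$. There is a compact set $\mathcal C\subset\{\Im t<0\}$ with the following property. If $v\ge0$ is superharmonic on $S$, $|t_0|\ge2$ and $|\arg t_0|\le\pi/4$, then
$$\min_{\mathcal C}v\lesssim|t_0|^{2/3}v(t_0).$$
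\end{lemma}

\begin{proof}
The map $\zeta=(e^{i\pi/4}t)^{2/3}$ sends $S$ onto $\{\Re\zeta>0\}$. Let $\mathcal C$ be the preimage of the disc $|\zeta-1|\le1/10$. By the minimum principle, outside this disc,
$$v\ge\frac{\min_{\mathcal C}v}{\log21}\,\log\Big|\frac{\zeta+1}{\zeta-1}\Big| .$$
At $t_0$ we have $|\arg\zeta|\le\pi/3$, so the last logarithm is $\gtrsim|\zeta|^{-1}=|t_0|^{-2/3}$.
\end{proof}

The second lemma carries the bound from there to a line near the boundary. Let $0<\beta\le1$. A \emph{$\beta$-measure} is a measure $\lambda$ on $[-A,A]$ such that $\lambda(J)\le|J|^\beta$ for every interval $J$. Lebesgue measure is a $1$-measure. From now on, constants may also depend on $\beta$.

\begin{lemma}\label{L5}
Let $v\ge0$ be superharmonic on the upper half-plane. Suppose that $v(t_1)\le M$ for some $t_1$ in a fixed compact subset of this half-plane. Then, for $\eta>0$ bounded and for every $\beta$-measure $\lambda$,
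$$\int v(t+i\eta)\,\dd\lambda(t)\lesssim\eta^{\beta-1}M,\qquad\int\exp\Big(\frac{c\,\eta\,v(t+i\eta)}M\Big)\dd\lambda(t)\lesssim1,$$
where $c>0$ does not depend on $v$, $\eta$ or $\lambda$.
\end{lemma}

\begin{proof}
The Green function of the half-plane is
$$\Gamma(p,\zeta)=\tfrac12\log\Big(1+\frac{4\Im p\,\Im\zeta}{|p-\zeta|^2}\Big).$$
By the Riesz--Herglotz representation \cite{AG}, we have $v=\int k_\zeta\,\dd\mu(\zeta)$ for a positive measure $\mu$ of mass $v(t_1)$. Here $k_\zeta=\Gamma(\cdot,\zeta)/\Gamma(t_1,\zeta)$ if $\Im\zeta>0$, and $k_\zeta$ is the limit of this quotient if $\zeta\in\R\cup\{\infty\}$. We claim that
\begin{equation}\label{kernel}
k_\zeta(t+i\eta)\lesssim1+\frac1\eta\log\Big(1+\frac{\eta^2}{(t-\Re\zeta)^2}\Big),\qquad|t|\le A.
\end{equation}

Write $p=t+i\eta$, and note that $\Gamma(t_1,\zeta)\gtrsim\Im\zeta/(1+|\zeta|^2)$. If $|\zeta|$ is large, this gives $k_\zeta(p)\lesssim1$. Otherwise it gives $k_\zeta(p)\lesssim\Gamma(p,\zeta)/\Im\zeta$, and there are two cases. If $|p-\zeta|\ge\eta/2$, this quotient is at most
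$$2\eta/|p-\zeta|^2\lesssim\eta/(\eta^2+(t-\Re\zeta)^2),$$
and we use $u/(1+u)\le\log(1+u)$. If $|p-\zeta|<\eta/2$, then $\Im\zeta\asymp\eta$, and (\ref{kernel}) follows from the formula for $\Gamma$.

Splitting the integrals dyadically in $|t-\Re\zeta|$, we deduce from (\ref{kernel}) that
$$\int k_\zeta(t+i\eta)\,\dd\lambda\lesssim\eta^{\beta-1},\qquad\int e^{c\eta k_\zeta(t+i\eta)}\,\dd\lambda\lesssim1$$
uniformly in $\zeta$, provided $c$ is small compared with $\beta$. We conclude by integrating against $\mu$, using Jensen's inequality for the second bound.
\end{proof}

\section{A lower bound on the determinant}\label{s:key}

We now assume Hypothesis \ref{H1}. We write $\mathfrak a_t$, $G_t$ and $f_t$ for the objects associated with $q=V+tW$, where $t$ may be complex. Set
$$\alpha:=\frac1{\log R}\le\frac1{12},\qquad M(z):=R^{d-1}(\log R)\,K(z)^{5/3}\,y^{-\alpha}.$$
Note that $y^{-\alpha}\le e^p$ when $y\ge R^{-p}$.

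\begin{proposition}\label{P2}
Let $z\in\cK$ with $K(z)<\infty$. Then $\log|f_t(z)|\lesssim M(z)$ for all $t\in[-A,A]$. Moreover, for every $\beta$-measure $\lambda$,
\begin{align}
\int\big|\log|f_t(z)|\big|\,\dd\lambda(t)&\lesssim y^{\beta-1}M(z),\label{first}\\
\int\exp\Big(\frac{c\,y\,\big|\log|f_t(z)|\big|}{M(z)}\Big)\dd\lambda(t)&\lesssim1.\label{expo}
\end{align}
\end{proposition}

\begin{proof}
We fix $z$, and write $K=K(z)$. Set $\eta:=ay/A$ and $t_*:=A+b^2+1$, and consider the sector
$$\Sigma:=\{\Im t<\eta\}\cup\{\Re t>t_*\}=t_*+i\eta+S .$$

\textbf{Step 1: Estimates on $G_t$.}
By Lemma \ref{L2}, the boundary term in (\ref{form}) has non-negative real part and non-positive imaginary part. If $\Im t<\eta$, we get
$$-\Im\mathfrak a_t(u,u)\ge ay\|u\|^2,\qquad\Re\mathfrak a_t(u,u)\ge\|\nabla u\|^2-C(1+|t|)\|u\|^2 .$$
If $\Re t>t_*$, we get
\begin{equation}\label{coercive}
\Re\mathfrak a_t(u,u)\ge\|\nabla u\|^2+(1+\Re t-t_*)\|u\|^2 .
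\end{equation}
In both cases, $\|u\|_{H^1}^2\lesssim(1+|t|)y^{-1}|\mathfrak a_t(u,u)|$. By the Lax--Milgram lemma, $G_t$ is defined and holomorphic on $\Sigma$.

The trace inequality $\|\gamma u\|^2\lesssim\|u\|\,\|u\|_{H^1}$ holds uniformly in $R\ge1$. Combining it with the bounds above, and with (\ref{coercive}) in particular, we obtain
\begin{equation}\label{G}
\|G_t\|\lesssim\frac{1+|t|}y\quad(t\in\Sigma),\qquad\qquad\|G_{t_*+\tau}\|\lesssim\tau^{-1/2}\quad(\tau\ge1).
\end{equation}

\textbf{Step 2: A harmonic majorant.}
The operator $\Theta$ does not depend on $t$. By Lemma \ref{L2},
$$\|\Theta\|\lesssim K,\qquad\|\Theta\|_1\lesssim R^{d-1}K,\qquad\sum_\ell m_\ell|\Theta_\ell|^\alpha\lesssim R^{d-1}K^\alpha+\alpha^{1-d}\lesssim R^{d-1}K^\alpha .$$
Weyl's inequality and the bound $\log(1+u)\le u^\alpha/\alpha$ give, for $t\in\Sigma$,
$$\log|f_t|\le\sum_\ell m_\ell\log\big(1+\|G_t\||\Theta_\ell|\big)\lesssim B\,(1+|t|)^{1/12},$$
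where $B:=R^{d-1}(\log R)K^{1/12}y^{-\alpha}\le M(z)$. This proves the first assertion.

The function
$$h(t):=CB\Big(1+\Re\big[(e^{i\pi/4}(t-t_*-i\eta))^{1/12}\big]\Big)$$
is harmonic on $\Sigma$, and comparable to $CB(1+|t|)^{1/12}$. If $C$ is large enough, $v:=h-\log|f_t|$ is therefore non-negative on $\Sigma$. It is superharmonic, since $f_t\not\equiv0$ by the next step.

\textbf{Step 3: A point where the sample is nearly an obstacle.}
Take $\tau=C'K^2$ and $t_0=t_*+\tau$. By (\ref{G}), we have $\|G_{t_0}\Theta\|\le1/2$ if $C'$ is large. For a trace class operator $X$ of norm at most $1/2$,
$$|\det(\mathrm{Id}+X)|^{-1}=\big|\det\big(\mathrm{Id}-(\mathrm{Id}+X)^{-1}X\big)\big|\le e^{2\|X\|_1}.$$
Hence $-\log|f_{t_0}|\le2\|G_{t_0}\|\|\Theta\|_1\lesssim R^{d-1}$. It follows that
$$v(t_0)\lesssim B\tau^{1/12}\lesssim BK^{1/6}.$$

\textbf{Step 4: Returning to the real axis.}
By Lemma \ref{L4}, there is $t_1\in t_*+i\eta+\mathcal C$ such that
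$$v(t_1)\lesssim\tau^{2/3}BK^{1/6}\lesssim R^{d-1}(\log R)\,K^{\frac43+\frac16+\frac1{12}}\,y^{-\alpha}\le M(z).$$
We apply Lemma \ref{L5} in the half-plane $\{\Im t<\eta\}$, whose boundary is at distance $\eta\asymp y$ from the real axis. On $[-A,A]$, we have $|\log|f_t||\le h+v$ and $h\lesssim M(z)$. This gives (\ref{first}) and (\ref{expo}).
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{s:end}

Splitting the integral dyadically in $y$, we deduce from (\ref{strip}) that, for $R$ large enough that $\alpha\le\beta/2$,
\begin{equation}\label{Mint}
\int_{\cK\cap\{y\le\delta\}}y^{\beta-1}M(z)\,\dd^2z\lesssim R^{d-1}(\log R)\,\delta^{\beta-\alpha}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}]
We integrate (\ref{reduction}) in $t$, and use (\ref{first}) and (\ref{Mint}) with $\beta=1$. Since $\delta^{-\alpha}\le e$, the result is $O(R^{d-1}\delta^{-1}\log R)$.
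\end{proof}

For Theorem \ref{T2}, we need a tail bound on
$$D_R(q):=\int_\cK\big|\log|f(z)|\big|\,\dd^2z .$$
This quantity depends only on the restriction of $q$ to $B_R$.

\begin{lemma}\label{L6}
For every $p>0$ and $\beta$, there is $C$ such that the following holds for large $R$. For all $V,W$ satisfying Hypothesis \ref{H1}, and for every $\beta$-measure $\lambda$,
$$\lambda\big\{t:\ D_R(V+tW)>CR^{d-1}(\log R)^3\big\}\le R^{-p}.$$
\end{lemma}

\begin{proof}
Let $y_0:=R^{-(p+1)/\beta}$. We write $D_R=D'+D''$, where $D'$ is the integral over $y\ge y_0$. By (\ref{first}), (\ref{Mint}) and Markov's inequality,
$$\lambda\{D''>R^{d-1}\}\lesssim R^{-p-1}\log R.$$

There are $O(\log R)$ dyadic scales between $y_0$ and $b$, so (\ref{strip}) gives
$$Y:=\int_{\cK\cap\{y\ge y_0\}}\frac{M(z)}y\,\dd^2z\lesssim R^{d-1}(\log R)^2 .$$
We apply Jensen's inequality for the probability measure $M(z)\,\dd^2z/(yY)$ on this set, and then (\ref{expo}). This yields $\int e^{cD'/Y}\dd\lambda\lesssim1$. Hence
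$$\lambda\{D'>c^{-1}(p+1)Y\log R\}\lesssim R^{-p-1},$$
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By (\ref{reduction}), $q$ is regular as soon as $D_R(q)=O(R^{d-1}(\log R)^3)$ along the integers, for each of countably many boxes $\cK$. So we may fix $\cK$.

\textbf{The first point.}
Since $A$ can be enlarged, it is enough to consider $t\in[-A,A]$. The set of $t$ for which the bound on $D_R(V+tW)$ fails is a Borel set. By Lemma \ref{L6} with $p=2$ and the Borel--Cantelli lemma, it is negligible for every $\beta$-measure, whatever the value of $\beta>0$. By Frostman's lemma \cite{Ma}, it has Hausdorff dimension zero.

\textbf{The second point.}
After rescaling $u$ and the $\omega_j$, we may assume that $W:=\sum_ju(\cdot-j)\ge1$. Then $V=q$ and $W$ satisfy Hypothesis \ref{H1} with a deterministic $A$. Let $\mathcal B_R$ be the set of potentials such that $D_R>CR^{d-1}(\log R)^3$, where $C$ is given by Lemma \ref{L6} for $\beta=1$ and $p=d+4$.

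Replacing $q$ by $q+tW$ adds $t$ to each $\omega_j$, and only $O(R^d)$ of these variables affect $D_R$. Since their density has bounded variation, their joint law changes by $O(R^d|t|)$ in total variation. Averaging over $0\le t\le R^{-d-2}$, we get
$$\mathbb P(q\in\mathcal B_R)\le O(R^{-2})+R^{d+2}\int_0^{R^{-d-2}}\mathbb P(q+tW\in\mathcal B_R)\,\dd t=O(R^{-2}),$$
where the last step uses Fubini's theorem and Lemma \ref{L6}. The Borel--Cantelli lemma concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
By scaling, $R^{-1}\Res(V+tW,1)=\Res(q_R,R)$, where
$$q_R:=R^{-2}V(\cdot/R)+R^{-2}t\,W(\cdot/R).$$
If $\lambda$ is a $\beta$-measure, then so is $R^{-2\beta}$ times its image under $t\mapsto t/R^2$. Lemma \ref{L6} with $p=4$ thus gives
$$\lambda\{t:\ D_R(q_R)>CR^{d-1}(\log R)^3\}\le R^{-2}.$$
As above, for all $t$ outside a set of dimension zero and for all $\varphi$, we have $\cE_R(q_R,\varphi,1)=o(R^d)$ along the integers.

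Since $\|q_R\|_\infty\to0$, the Feynman--Kac formula shows that the diagonal of the heat kernel of $-\Delta+q_R$ converges uniformly to the free one. Convergence of Laplace transforms then gives $R^{-d}T_R(q_R,\varphi)\to|B_1|n_0(\varphi)$. This proves the result for integer $R$. The general case follows because $R/\lfloor R\rfloor\to1$.
\end{proof}

\begin{remark}\label{rem:upper}
An exceptional potential can only have too few resonances near the real axis. More precisely, with the notation of Corollary \ref{C1}, every bounded $q$ with a density of states satisfies
$$\limsup_{R\to\infty}R^{-d}N_R(q)\le|B_1|\,n_q([a,b])$$
for any $\delta_R\to0$.

To see this, let $\psi\in C_c^\infty((0,\infty))$ satisfy $\psi\ge\one_{[a,b]}$, and set $\varphi(x+iy)=(\psi(x)+y)_+^3$ for $y\le0$. This function is $C^2$, and it is smooth on the real axis, which is all that the proof of Proposition \ref{P1} uses. For $\delta$ small and fixed, $\Delta\varphi_\delta\ge0$ in the lower half-plane. The upper bound $\log|f|\lesssim M$ of Proposition \ref{P2} then gives $\cE_R(q,\varphi,\delta)\le C_\delta R^{d-1}\log R$. It remains to let $R\to\infty$, then $\delta\to0$, and then $\psi\to\one_{[a,b]}$.
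\end{remark}

\end{document}
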